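\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[left=2.3cm,top=3cm,right=2.3cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{construction}{Construction}
\newtheorem*{notation}{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\a}{\mathbf{a}}
\renewcommand{\b}{\mathbf{b}}
\renewcommand{\c}{\mathbf{c}}
\renewcommand{\d}{\mathbf{d}}
\renewcommand{\v}{\mathbf{v}}
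\newcommand{\w}{\mathbf{w}}

\title[Fourier majorants and Weyl's theorem for the Gauss map]{Fourier majorants and Weyl's theorem for ergodic measures of the Gauss map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be any ergodic measure for the Gauss map with positive entropy and finite Lyapunov exponent. Its Fourier transform may decay arbitrarily slowly. We prove that, outside a set of small measure and up to a factor $R^\eps$, the measure $\mu$ nevertheless lies below a probability measure whose Fourier transform is at most $R^{-\eta}$ at \emph{every} frequency beyond $R$. Here $\eta>0$ depends only on the dimension of $\mu$. It follows that Weyl's metric theorem holds for $\mu$ with a power saving: for every increasing sequence of integers $(s_k)$, the sequence $(s_kx)$ has discrepancy $O(N^{-\eta/3})$ modulo $1$ at $\mu$ almost every $x$. For lacunary sequences the discrepancy is $O(N^{-1/2+\eps})$, as for Lebesgue measure. No Gibbs property, mixing, tail bound or lower threshold on the dimension is assumed. The proof is a differencing argument over blocks of geometrically growing length, which ends in a sum-product estimate.
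\end{abstract}

\maketitle

\section{Introduction and the main results}

\subsection{Fourier decay and Weyl's theorem}

For a finite Borel measure $\mu$ on $[0,1]$ put $\widehat\mu(\xi)=\int e^{-2\pi i\xi x}\,d\mu(x)$, $\xi\in\R$. One calls $\mu$ a \emph{Rajchman measure} if $\widehat\mu(\xi)\to0$ as $|\xi|\to\infty$, and speaks of \emph{polynomial decay} if $\widehat\mu(\xi)=O(|\xi|^{-\eta})$ for some $\eta>0$.

Much of the interest in these notions comes from uniform distribution. A real sequence $(s_k)$ is \emph{separated} if $\inf_k(s_{k+1}-s_k)>0$. It is \emph{lacunary} if $s_1>0$ and $\inf_k s_{k+1}/s_k>1$. The \emph{discrepancy} of $(s_kx)$ is
$$D_N(x)=\sup_{J}\Big|\frac{\#\{k\le N: s_kx \bmod 1\in J\}}{N}-|J|\Big|,$$
where $J$ runs over the subintervals of $[0,1)$. Weyl \cite{Weyl} proved that $D_N(x)\to0$ for Lebesgue almost every $x$ whenever $(s_k)$ is separated. Cassels \cite{Cassels} and Erd\H{o}s and Koksma \cite{EK} sharpened this to $D_N(x)=O(N^{-1/2+\eps})$. The criterion of Davenport, Erd\H{o}s and LeVeque \cite{DEL} extends Weyl's theorem to all measures with polynomial decay. The Rajchman property alone is not enough, as Lyons \cite{Lyons} constructed a Rajchman measure carried by non-normal numbers.

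Kaufman \cite{Kaufman} and Queff\'elec and Ramar\'e \cite{QR} built measures with polynomial decay on the sets $B_N$ of numbers whose partial quotients are at most $N$. Jordan and Sahlsten explained these examples by the dynamics of the \emph{Gauss map} $T(x)=1/x\bmod 1$ on $X=[0,1]\setminus\mathbb{Q}$. Write $a_1(x),a_2(x),\dots$ for the partial quotients of $x$.

\begin{theorem}[Jordan--Sahlsten \cite{JS}]\label{thm:js}
A Gibbs measure $\mu$ for $T$ has polynomial Fourier decay provided that $\dim\mu>1/2$ and $\mu(a_1\ge n)=O(n^{-\delta})$ for some $\delta>0$. Such a measure therefore satisfies Weyl's theorem for every increasing sequence of integers.
\end{theorem}

The restriction on the dimension has since been removed, and the decay has been extended to many nonlinear systems. See Bourgain and Dyatlov \cite{BD}, Li \cite{Li}, Sahlsten and Stevens \cite{SS0,SS}, Algom, Rodriguez Hertz and Wang \cite{ARW}, Baker and Sahlsten \cite{BS}, and the survey \cite{Survey}. Explicit exponents for Patterson--Sullivan measures appear in \cite{LS}. All of these works concern measures whose digits are close to independent, such as Bernoulli and Gibbs measures.

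A second line of work goes back to Host \cite{Host}, who showed that for the maps $x\mapsto bx \bmod 1$ positive entropy alone forces normality in coprime bases. Hochman and Shmerkin \cite{HS} and B\'ar\'any, K\"aenm\"aki, Py\"or\"al\"a and Wu \cite{BKPW} obtained normality for nonlinear systems, including finitely many branches of the Gauss map, when the measure is quasi-Bernoulli. These results are about geometric sequences, and they give no rate.

\subsection{Ergodic measures of positive entropy}

The question behind \cite{JS} is which invariant measures of the Gauss map enjoy polynomial Fourier decay and its consequences. We consider an arbitrary ergodic probability measure $\mu$ with entropy $h$ and Lyapunov exponent $\lambda=\int\log|T'|\,d\mu$ satisfying
\begin{equation}\label{eq:hyp}
h>0\quad\text{and}\quad\lambda<\infty.
\end{equation}
Its Hausdorff dimension is then $s=h/\lambda\in(0,1]$; see \cite[Theorem 4.4.2]{MU}.

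In this generality there is no rate of mixing, and $\widehat\mu$ has no rate of decay (Proposition \ref{prop:examples} below). However, metric theorems are usually proved by bounding the integral of a \emph{non-negative} function. For that purpose it suffices to bound $\mu$ from above by a measure with small Fourier transform. Our main result provides such majorants.

\begin{theorem}\label{thm:main}
For every $s\in(0,1]$ there is $\eta=\eta(s)\in(0,1/4]$ with the following property. Let $\mu$ be an ergodic measure for the Gauss map which satisfies \eqref{eq:hyp} and has dimension $s$, and let $\eps>0$. Then there is a Borel set $G$ with $\mu(G)>1-\eps$ such that, for every sufficiently large $R$, some probability measure $\nu_R$ on $[0,1]$ satisfies
\begin{equation}\label{eq:main}
\mu|_G\le R^{\eps}\nu_R\qquad\text{and}\qquad|\widehat{\nu_R}(\xi)|\le R^{-\eta}\quad\text{for all }|\xi|\ge R.
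\end{equation}
\end{theorem}

Thus every non-negative trigonometric polynomial $\phi(x)=\sum_jc_je^{2\pi i\xi_jx}$ with real frequencies obeys
\begin{equation}\label{eq:transfer}
\int_G\phi\,d\mu\le R^\eps\Big(\sum_{|\xi_j|<R}|c_j|+R^{-\eta}\sum_j|c_j|\Big).
\end{equation}
The essential point is that the frequencies may be arbitrarily large compared with $R$. The ergodic theorem compares $\mu$ with a product measure at scale $1/|\xi|$ only up to a factor $|\xi|^{\eps}$. This loss is fatal in Weyl's theorem, where the number $N$ of terms can be negligible compared with $s_N$. In \eqref{eq:transfer} we can take $R$ to be a power of $N$, whatever the sequence.

\begin{theorem}\label{thm:weyl}
Let $\mu$ and $\eta$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item For every separated sequence $(s_k)$ we have $D_N(x)=O(N^{-\eta/3})$ at $\mu$ almost every $x$.
\item Suppose that $s_{k+1}-s_k\ge ck^{2/\eta}$ for some $c>0$ and all $k$, as is the case for lacunary sequences. Then at $\mu$ almost every $x$ we have $D_N(x)=O(N^{-1/2+\delta})$ for every $\delta>0$.
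\end{enumerate}
\end{theorem}

This removes the Gibbs, tail and dimension hypotheses from the equidistribution statement of Theorem \ref{thm:js}, and adds a power saving. Taking $s_k=b^k$, we find that $\mu$ almost every number is normal in every base $b$, and that digit frequencies converge at the rate $N^{-1/2+\delta}$. The exponent $1/2$ is best possible, already for the Gauss measure. The same bound holds for $(\beta^kx)$ with any fixed real $\beta>1$.

\begin{corollary}\label{cor:rajchman}
Every ergodic measure satisfying \eqref{eq:hyp} is Rajchman. Every compact $T$ invariant subset of $X$ with positive topological entropy supports a Rajchman measure and contains absolutely normal numbers.
\end{corollary}

Kaufman's measures were applied to Littlewood's conjecture by Pollington and Velani \cite{PV}, and to inhomogeneous approximation in \cite{PVZZ}. Up to an arbitrarily small power of the logarithm, positive entropy suffices here too. We write $\|\cdot\|$ for the distance to the nearest integer.

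\begin{corollary}\label{cor:littlewood}
Let $\mu$ be ergodic and satisfy \eqref{eq:hyp}, and let $\gamma\in\R$ and $\delta>0$. If $(s_k)$ is lacunary, then for $\mu$ almost every $x$ the inequality $\|s_kx-\gamma\|\le k^{-1+\delta}$ has infinitely many solutions. In particular, for every badly approximable $\alpha$,
$$\liminf_{q\to\infty}\,q(\log q)^{1-\delta}\|q\alpha\|\,\|qx-\gamma\|=0\quad\text{for $\mu$ almost every }x.$$
\end{corollary}

The following examples show that these statements cannot be derived from a decay rate for $\widehat\mu$, and that neither condition in \eqref{eq:hyp} can be dropped.

\begin{proposition}\label{prop:examples}
\leavevmode
\begin{enumerate}
\item For every function $\rho:[0,\infty)\to(0,1]$ decreasing to $0$, there is an ergodic measure on $B_2$ with positive entropy such that $\widehat\mu(\xi)\ne O(\rho(|\xi|))$.
\item Some non-atomic ergodic measure on $B_2$ is not Rajchman.
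\item Some Bernoulli measure for $T$ with finite positive entropy is not Rajchman.
\end{enumerate}
\end{proposition}

Several ingredients of the proof are borrowed. Regular words are used as in \cite{Kaufman,JS}, and the mirror symmetry of continuants as in \cite{QR}. The comparison of two branches through their nonlinearities is familiar from Dolgopyat's method \cite{Dolgopyat}. The estimate for moderate frequencies follows the block decomposition of \cite{BD,SS} and rests on Bourgain's sum-product theorem \cite{Bourgain}. The use of a majorant with small Fourier transform is in the spirit of \cite{Green} and of the modified Fourier dimension of \cite{EPS}. The new step is an induction which alternates Weyl differencing with domination of the measure. It reduces frequencies of unbounded size to moderate ones with no loss in the exponent.

Sections \ref{sec:cf} and \ref{sec:entropy} collect what we need from continued fractions and ergodic theory. Section \ref{sec:regular} introduces regular words and the domination inequality. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and the remaining statements in Section \ref{sec:applications}. We close with some open problems.

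\section{Continued fractions and the Gauss map}\label{sec:cf}

The standard facts in this section can be found in \cite{Khinchin}. The inverse branches of $T$ are $T_a(x)=1/(x+a)$, $a\in\N$. For a word $\a=(a_1,\dots,a_n)$ of length $|\a|=n$ we write
$$T_\a=T_{a_1}\circ\dots\circ T_{a_n},\qquad I_\a=T_\a([0,1]),\qquad x_\a=T_\a(0).$$
Intervals $I_\a$ belonging to distinct words of the same length have disjoint interiors. Let $q(\a)$ be the denominator of $x_\a$, and let $\a^\leftarrow=(a_n,\dots,a_1)$ be the mirror image of $\a$. Then $q(\a^\leftarrow)=q(\a)$, and
\begin{equation}\label{eq:derivative}
T_\a'(x)=\frac{(-1)^n}{q(\a)^2(1+\alpha_\a x)^2},\qquad\text{where }\alpha_\a:=x_{\a^\leftarrow}\in(0,1].
\end{equation}
In particular $|T_\a'|$ and $|I_\a|$ lie between $\frac14q(\a)^{-2}$ and $q(\a)^{-2}$. Note also that $\alpha_{\c\a}\in I_{\a^\leftarrow}$ for every word $\c$, empty or not.

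The \emph{nonlinearity} of a $C^2$ function $F$ with non-vanishing derivative is $\cN F=F''/F'=(\log|F'|)'$. It satisfies the chain rule
\begin{equation}\label{eq:chain}
\cN(F\circ T_\a)=(\cN F\circ T_\a)\,T_\a'+\cN T_\a.
\end{equation}

\begin{lemma}\label{lem:nonlinear}
For any words $\a,\b$ we have $|\cN T_\a|\le2$ and $|\cN T_\a-\cN T_\b|\ge\frac12|\alpha_\a-\alpha_\b|$ on $[0,1]$.
\end{lemma}

\begin{proof}
By \eqref{eq:derivative}, $\cN T_\a(x)=-2\alpha_\a/(1+\alpha_\a x)$. Hence
$$\cN T_\a(x)-\cN T_\b(x)=\frac{2(\alpha_\b-\alpha_\a)}{(1+\alpha_\a x)(1+\alpha_\b x)}.\qedhere$$
\end{proof}

\section{Entropy and the ergodic theorem}\label{sec:entropy}

From now on $\mu$ is ergodic and satisfies \eqref{eq:hyp}, and $s=h/\lambda$. Since $\log|T'|\ge2\log a_1$, the function $\log a_1$ is integrable. So the generating partition by the first digit has finite entropy.

By invariance, for each $a\in\N$ the measure $E\mapsto\mu(T_aE)$ is at most $\mu$. Choose a Borel density for it and denote this density by $y\mapsto g(T_ay)$. This defines a function $g:X\to[0,1]$, the conditional probability of the first digit given all the later ones, and $\int-\log g\,d\mu=h$. Put $g_n=\prod_{i=0}^{n-1}g\circ T^i$. Iterating the definition of $g$ gives
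\begin{equation}\label{eq:disintegration}
\int\phi\,d\mu=\int\sum_{\a\in\N^n}g_n(T_\a y)\,\phi(T_\a y)\,d\mu(y)
\end{equation}
for all Borel functions $\phi\ge0$. We know nothing about $g$ beyond measurability. The only statistical information we use is the following form of the theorems of Birkhoff and Shannon--McMillan--Breiman.

\begin{lemma}\label{lem:ergodic}
For $\mu$ almost every $x$ the following holds as $N\to\infty$, uniformly in $0\le i<j\le N$. The word $\v=(a_{i+1}(x),\dots,a_j(x))$ satisfies
$$\log\mu(I_\v)=-h|\v|+o(N),\qquad\log q(\v)^2=\lambda|\v|+o(N),\qquad\log g_{|\v|}(T^ix)=-h|\v|+o(N).$$
\end{lemma}

\begin{proof}
If $f\in L^1(\mu)$, then subtracting two Birkhoff sums gives $\sum_{l=i}^{j-1}f(T^lx)=(j-i)\int f\,d\mu+o(N)$ uniformly. The choices $f=\log|T'|$ and $f=-\log g$ prove the last two claims.

For the first claim let $f=-\log g$, and let $f_m(x)=-\log\big(\mu(I_{a_1(x)\dots a_m(x)})/\mu(I_{a_2(x)\dots a_m(x)})\big)$. By martingale convergence $f_m\to f$ almost everywhere, and $\sup_mf_m\in L^1(\mu)$ by Chung's lemma \cite{Chung}. So $\Delta_r=\sup_{m\ge r}|f_m-f|$ is integrable, and $\int\Delta_r\,d\mu\to0$ as $r\to\infty$. Since $-\log\mu(I_\v)=\sum_{l=i}^{j-1}f_{j-l}(T^lx)$, we have
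$$\Big|\log\mu(I_\v)+\sum_{l=i}^{j-1}f(T^lx)\Big|\le\sum_{l<N}\Delta_r(T^lx)+r\max_{l<N}\Delta_1(T^lx)=N\int\Delta_r\,d\mu+o(N).$$
As $r$ is arbitrary, the claim follows.
\end{proof}

\section{Regular words and domination of the measure}\label{sec:regular}

Fix a small $\eps>0$ and an integer $B\ge1$. The value of $B$ is given in Section \ref{subsec:parameters} and depends only on $s$.

\begin{notation}
We put $Q=Q_n=e^{\lambda n}$, so that $e^{hn}=Q^s$ and $Q_{3n}=Q^3$. We write $U\lesssim V$ if $U\le Q^{C\eps}V$ for all $n\ge n_0$. Here $C$ depends only on $s$, while $n_0$ may depend on $\mu$ and $\eps$. This notation absorbs powers of $n$ and constants depending on $\mu$. We write $U\approx V$ if $U\lesssim V\lesssim U$.
\end{notation}

\begin{construction}
Call a word \emph{$n$-regular} if every block $\v$ of consecutive letters in it satisfies
$$\big|\log\mu(I_\v)+h|\v|\big|\le\eps\log Q\qquad\text{and}\qquad\big|\log q(\v)^2-\lambda|\v|\big|\le\eps\log Q.$$
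Let $\cW_n$ be the set of $n$-regular words of length $n$. Each of their intervals has mass at least $Q^{-s-\eps}$, so $\#\cW_n\le Q^{s+\eps}$. Define
$$\Gamma_n=\big\{x\in X:(a_1(x),\dots,a_{Bn}(x))\text{ is $n$-regular and }g_n(x)\le Q^{\eps-s}\big\}$$
and
$$\Omega_n=\bigcap_{j\ge0}T^{-(3^j-1)n/2}\,\Gamma_{3^jn}.$$
Thus a point of $\Omega_n$ is regular on consecutive blocks of lengths $n,3n,9n,\dots$, and
\begin{equation}\label{eq:nested}
\Omega_n=\Gamma_n\cap T^{-n}\Omega_{3n}.
\end{equation}
\end{construction}

\begin{lemma}\label{lem:typical}
The measure of $\bigcap_{n\ge m}\Omega_n$ tends to $1$ as $m\to\infty$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:ergodic} to the first $(B+1)N$ digits. It shows that almost every $x$ satisfies $T^Mx\in\Gamma_N$ for all large $N$ and all $0\le M\le N$. Taking $N=3^jn$ and $M=(3^j-1)n/2$, we see that almost every $x$ belongs to $\Omega_n$ for all large $n$.
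\end{proof}

The next lemma makes the first $n$ digits uniformly distributed and independent of \emph{all} the later ones. The price depends only on $n$.

\begin{lemma}[Domination]\label{lem:domination}
For every Borel function $\phi\ge0$,
$$\int_{\Omega_n}\phi\,d\mu\le Q^{\eps}\int_{\Omega_{3n}}Q^{-s}\sum_{\a\in\cW_n}\phi(T_\a y)\,d\mu(y).$$
\end{lemma}

\begin{proof}
Apply \eqref{eq:disintegration} to $\phi\mathbf 1_{\Omega_n}$. If $|\a|=n$ and $T_\a y\in\Omega_n$, then by \eqref{eq:nested} we have $\a\in\cW_n$, $g_n(T_\a y)\le Q^{\eps-s}$ and $y\in\Omega_{3n}$.
\end{proof}

For $n\le\ell\le3Bn$, let $\cV_\ell$ be the set of $3n$-regular words of length $\ell$; the dependence on $n$ is suppressed. Then $\cW_n\subset\cV_n$ and $\cW_{3n}=\cV_{3n}$.

\begin{lemma}\label{lem:counting}
We have $\#\cV_\ell\approx e^{h\ell}$. If $\a$ is uniformly distributed in $\cV_\ell$ and $J$ is an interval of length at least $Q^{-1}$, then
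$$\P(I_\a\cap J\ne\emptyset)\lesssim|J|^s\qquad\text{and}\qquad\P(I_{\a^\leftarrow}\cap J\ne\emptyset)\lesssim|J|^s.$$
\end{lemma}

\begin{proof}
The intervals $I_\a$, $\a\in\cV_\ell$, have mass $\approx e^{-h\ell}$. They cover $\Gamma_{3n}$, which has mass at least $1/2$ for large $n$. This gives the cardinality.

We may assume that $|J|\le1$. Choose $0\le j\le n$ with $e^{-\lambda(j+1)}<|J|\le e^{-\lambda j}$, and split $\a=\v\w$ with $|\v|=j$. The possible intervals $I_\v$ have disjoint interiors and length $\approx|J|$, so the number of them which meet $J$ is $\lesssim1$. There are $\lesssim e^{h(\ell-j)}$ choices for $\w$. Hence the first probability is $\lesssim e^{-hj}\approx|J|^s$.

For the second one, split $\a=\w\v$ with $|\v|=j$. Then $I_{\a^\leftarrow}\subset I_{\v^\leftarrow}$ and $q(\v^\leftarrow)=q(\v)$, so the same count applies.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

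\subsection{Overview}

The majorant is the measure on the right-hand side of Lemma \ref{lem:domination}. Its Fourier transform is the integral of an exponential sum over $\cW_n$, and we show that this sum is small in $L^1(\mu|_{\Omega_{3n}})$.

\begin{enumerate}
\item Suppose that the derivatives of the phases are at most $Q^B$. Then the sum depends essentially on $O(n)$ digits of $y$. Its modulus is non-negative, so we may replace $\mu$ by a product measure and apply a sum-product estimate.

\item Suppose that the derivatives are larger. We square the sum, which again gives a non-negative function, and apply Lemma \ref{lem:domination} to the next $3n$ digits. Expanding the square produces sums over $\cW_{3n}$ whose phases are differences of the old ones.

\item Different branches have different nonlinearities, so the new phases still have large derivatives. On the short intervals $I_\b$, $\b\in\cW_{3n}$, they are almost affine. The new sums are therefore of the same type as the old one.

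\item A saving of $Q^{-3\kappa}$ at generation $3n$ gives a saving of about $Q^{-3\kappa/2}$ at generation $n$. This leaves room for the loss $Q^{C\eps}$. The step can thus be repeated any number of times, until the blocks are long enough for (1) to apply.
\end{enumerate}

\subsection{Fixing parameters}\label{subsec:parameters}

We use the following consequence of Bourgain's discretized sum-product theorem \cite{Bourgain}. It is a special case of \cite[Proposition 3.2]{BD}.

\begin{theorem}[Bourgain, Bourgain--Dyatlov]\label{thm:sumproduct}
For every $\delta_0>0$ there are $k\in\N$, $\tau\in(0,1]$ and $C>0$ with the following property. Let $\omega\in\R$, $|\omega|\ge1$, and let $m_1,\dots,m_k$ be Borel measures on $[1,2]$ of mass at most $1$. Suppose that
$$(m_j\times m_j)\{(u,v):|u-v|\le\sigma\}\le\sigma^{\delta_0}\qquad\text{for all }|\omega|^{-1}\le\sigma\le|\omega|^{-\tau}\text{ and all }j.$$
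Then
$$\Big|\int e^{2\pi i\omega u_1\cdots u_k}\,dm_1(u_1)\cdots dm_k(u_k)\Big|\le C|\omega|^{-\tau}.$$
\end{theorem}

Let $k$ and $\tau$ correspond to $\delta_0=s/5$, and put
$$A=2k+3,\qquad B=3A+4,\qquad\kappa=\frac{s\tau}{200}.$$
These numbers depend only on $s$. Throughout this section $\eps$ is small in terms of $s$, and $n$ is large in terms of $\mu$ and $\eps$.

\begin{definition}
A family $(F_\a)_{\a\in\cA}$ of real $C^2$ functions on $[0,1]$, indexed by a subset $\cA$ of $\cW_n$, is \emph{$n$-admissible} if
$$|F_\a'|\ge Q^A\qquad\text{and}\qquad|\cN F_\a-\cN T_\a|\le Q^{-1/2}$$
on $[0,1]$ for every $\a\in\cA$. We associate with it the sum
$$S(y)=Q^{-s}\sum_{\a\in\cA}e^{iF_\a(y)}.$$
\end{definition}

No upper bound on $|F_\a'|$ is imposed. By Lemma \ref{lem:nonlinear} we have $|\cN F_\a|\le3$, so $|F_\a'|$ varies by a factor of at most $e^3$ on $[0,1]$. Also $|S|\lesssim1$. Our goal is the following estimate.

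\begin{proposition}\label{prop:key}
There is $n_0=n_0(\mu,\eps)$ such that, for every $n\ge n_0$ and every $n$-admissible family,
$$\int_{\Omega_{3n}}|S|\,d\mu\le Q^{-\kappa}.$$
\end{proposition}

\subsection{Differences of phases}

Call a pair $(\a,\a')\in\cW_n^2$ \emph{separated} if $|\alpha_\a-\alpha_{\a'}|\ge Q^{-1/4}$. Since $\alpha_\a\in I_{\a^\leftarrow}$, Lemma \ref{lem:counting} gives
\begin{equation}\label{eq:pairs}
\#\{(\a,\a')\in\cW_n^2\text{ not separated}\}\lesssim Q^{2s-s/4}.
\end{equation}

\begin{lemma}\label{lem:difference}
Let $(F_\a)$ be $n$-admissible and let $(\a,\a')\in\cA^2$ be separated. Put $H=F_\a-F_{\a'}$ and $M=\max(|F_\a'|,|F_{\a'}'|)$. Then there is an interval $J$ of length $8Q^{-1/4}$ such that on $[0,1]\setminus J$ we have
$$\tfrac12Q^{-1/2}M\le|H'|\le2M\qquad\text{and}\qquad|\cN H|\le12Q^{1/2}.$$
\end{lemma}

\begin{proof}
The function $L=\log|F_\a'|-\log|F_{\a'}'|$ has derivative $\cN F_\a-\cN F_{\a'}$. By Lemma \ref{lem:nonlinear} and admissibility,
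$$|L'|\ge\tfrac12Q^{-1/4}-2Q^{-1/2}\ge\tfrac14Q^{-1/4}.$$
So $L$ is monotone, and the set $\{|L|\le Q^{-1/2}\}$ lies in an interval $J$ of length $8Q^{-1/4}$. Outside $J$ we have $|H'|\ge(1-e^{-|L|})M\ge\frac12Q^{-1/2}M$. The bounds $|H'|\le2M$ and $|H''|\le6M$ hold everywhere.
\end{proof}

\subsection{Moderate frequencies}

Let $Q^A\le\Lambda\le Q^B$, and define the integer $\ell$ by
\begin{equation}\label{eq:ell}
e^{\lambda\ell}\le\Lambda Q^{-2k-3/4}<e^{\lambda(\ell+1)}.
\end{equation}
Then $2n\le\ell\le(B-2k)n$. We consider the random word
\begin{equation}\label{eq:word}
\w=\c_0\b_1\c_1\cdots\b_k\c_k\d,
\end{equation}
whose blocks are independent, with $\c_0$ uniform in $\cV_\ell$ and all the other blocks uniform in $\cV_n$.

\begin{lemma}\label{lem:blocks}
Fix $\c_0\in\cV_\ell$. Let $H$ be a real $C^2$ function on $I_{\c_0}$ with $Q^{-1/2}\Lambda\lesssim|H'|\lesssim\Lambda$ and $|\cN H|\lesssim Q^{1/2}$. Then, averaging over the remaining blocks,
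$$\big|\E\,e^{iH(x_\w)}\big|\lesssim Q^{-s\tau/80}.$$
\end{lemma}

\begin{proof}
Let $\Phi=H\circ T_{\c_0\b_1\cdots\b_k\c_k}$, and let $\d'$ be an independent copy of $\d$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cs}
\big|\E\,e^{iH(x_\w)}\big|^2\le\E_{\c_1,\dots,\c_k,\d,\d'}\Big|\E_{\b_1,\dots,\b_k}\,e^{i(\Phi(x_\d)-\Phi(x_{\d'}))}\Big|.
\end{equation}

\emph{Linearisation.} By the mean value theorem and the chain rule, there are points $u_j\in I_{\c_j}$ such that
$$\Phi(x_\d)-\Phi(x_{\d'})=H'(u_0)\,\big(T_{\c_k}x_\d-T_{\c_k}x_{\d'}\big)\prod_{j=1}^kT_{\c_{j-1}\b_j}'(u_j).$$
Replacing each $u_j$ by $x_{\c_j}$ causes a relative error $\lesssim Q^{-1}$. For $j\ge1$ this follows from Lemma \ref{lem:nonlinear} and $|I_{\c_j}|\lesssim Q^{-1}$. For $j=0$ it follows from $|\cN H|\lesssim Q^{1/2}$ and $|I_{\c_0}|\lesssim Q^{-2}$. Put
$$\zeta_j(\b)=|T_{\c_{j-1}\b}'(x_{\c_j})|,\qquad\Theta=\pm H'(x_{\c_0})\big(T_{\c_k}x_\d-T_{\c_k}x_{\d'}\big),$$
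where the sign is that of the product of derivatives above. It depends only on the lengths of the blocks, so $\Theta$ does not depend on the $\b_j$. We have $\zeta_1\approx e^{-\lambda\ell}Q^{-1}$, and $\zeta_j\approx Q^{-2}$ for $j\ge2$. Hence \eqref{eq:ell} gives
\begin{equation}\label{eq:size}
Q^{1/4}|x_\d-x_{\d'}|\lesssim|\Theta|\prod_{j=1}^k\zeta_j(\b_j)\lesssim Q^{3/4}.
\end{equation}
So we may replace the phase in \eqref{eq:cs} by $\Theta\prod_j\zeta_j(\b_j)$, with an error $\lesssim Q^{-1/4}$. By Lemma \ref{lem:counting} we may also assume that $|x_\d-x_{\d'}|\ge Q^{-1/8}$, with an error $\lesssim Q^{-s/8}$.

\emph{Non-concentration.} Fix $j$ and $\c_{j-1}$, and let $Q^{-1}\le\sigma\le1$. Let $\b,\b',\c_j$ be independent and uniform in $\cV_n$. We claim that
\begin{equation}\label{eq:nonconc}
\P\big(|\log\zeta_j(\b)-\log\zeta_j(\b')|\le\sigma\big)\lesssim\sigma^{s/2}.
\end{equation}
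Since $\alpha_{\c_{j-1}\b}\in I_{\b^\leftarrow}$, Lemma \ref{lem:counting} shows that $|\alpha_{\c_{j-1}\b}-\alpha_{\c_{j-1}\b'}|\le\sigma^{1/2}$ with probability $\lesssim\sigma^{s/2}$. For any other pair $(\b,\b')$, the derivative of $\log|T_{\c_{j-1}\b}'|-\log|T_{\c_{j-1}\b'}'|$ has modulus at least $\frac12\sigma^{1/2}$, by Lemma \ref{lem:nonlinear}. The event in \eqref{eq:nonconc} then confines $x_{\c_j}$ to an interval of length $4\sigma^{1/2}$. This too has probability $\lesssim\sigma^{s/2}$, and the claim follows.

By Markov's inequality, the $\c_j$ for which the probability over $(\b,\b')$ alone exceeds $\sigma^{s/4}$ have probability $\lesssim\sigma^{s/4}$. Sum this over $j$ and over the dyadic $\sigma\in[Q^{-1},2Q^{-\tau/10}]$. Outside a set of $(\c_1,\dots,\c_k)$ of probability $\lesssim Q^{-s\tau/40}$, we obtain for every $j$ that
\begin{equation}\label{eq:goodc}
\P_{\b,\b'}\big(|\log\zeta_j(\b)-\log\zeta_j(\b')|\le\sigma\big)\le(2\sigma)^{s/4}\le\sigma^{s/5}\qquad\text{for all }Q^{-1}\le\sigma\le Q^{-\tau/10}.
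\end{equation}

\emph{Sum-product.} Fix such $\c_1,\dots,\c_k$, and fix $\d,\d'$ as above. Split the law of each $\zeta_j(\b_j)$ into its restrictions to dyadic intervals, of which $\lesssim1$ are needed. Rescale each restriction to $[1,2]$. The inner average in \eqref{eq:cs} becomes a sum of $\lesssim1$ integrals of the type in Theorem \ref{thm:sumproduct}. By \eqref{eq:size} their frequencies satisfy $Q^{1/10}\le|\omega|\le Q$. Since $|\log u-\log v|\le|u-v|$ on $[1,2]$, the hypothesis of that theorem follows from \eqref{eq:goodc}. The inner average is therefore $\lesssim Q^{-\tau/10}$.

Altogether, \eqref{eq:cs} is $\lesssim Q^{-1/4}+Q^{-s/8}+Q^{-s\tau/40}+Q^{-\tau/10}\lesssim Q^{-s\tau/40}$.
\end{proof}

\begin{lemma}\label{lem:moderate}
If $(F_\a)$ is $n$-admissible and $|F_\a'(0)|<Q^B$ for all $\a\in\cA$, then $\int_{\Omega_{3n}}|S|\,d\mu\lesssim Q^{-s\tau/160}$.
\end{lemma}

\begin{proof}
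We split $\cA$ into $\lesssim1$ parts according to the dyadic size of $|F_\a'(0)|$. So we may assume that $|F_\a'|\approx\Lambda$ for all $\a\in\cA$, where $Q^A\le\Lambda\le Q^B$. Let $\ell$ and $\w$ be as in \eqref{eq:ell} and \eqref{eq:word}.

The length $|\w|=\ell+(2k+1)n$ is at most $3Bn$. So every $y\in\Omega_{3n}\subset\Gamma_{3n}$ lies in $I_\w$ for some $3n$-regular value of $\w$. For such a value $\mu(I_\w)\approx e^{-h|\w|}$, and by Lemma \ref{lem:counting} this is $\approx$ the probability of that value. Moreover $|S'|\lesssim\Lambda$, so by \eqref{eq:ell} the oscillation of $S$ on $I_\w$ is $\lesssim\Lambda e^{-\lambda|\w|}\approx Q^{-1/4}$. Hence
$$\int_{\Omega_{3n}}|S|^2\,d\mu\lesssim Q^{-1/2}+\E|S(x_\w)|^2=Q^{-1/2}+Q^{-2s}\sum_{\a,\a'\in\cA}\E\,e^{i(F_\a-F_{\a'})(x_\w)}.$$
By \eqref{eq:pairs}, the pairs which are not separated contribute $\lesssim Q^{-s/4}$. For a separated pair, let $H$ and $J$ be as in Lemma \ref{lem:difference}. By Lemma \ref{lem:counting}, the interval $I_{\c_0}$ meets $J$ with probability $\lesssim Q^{-s/4}$. For every other $\c_0$, Lemma \ref{lem:blocks} applies to $H$. Thus $\int_{\Omega_{3n}}|S|^2\,d\mu\lesssim Q^{-s\tau/80}$, and the Cauchy--Schwarz inequality finishes the proof.
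\end{proof}

\subsection{Large frequencies}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Fix $D>0$. We prove the proposition for the families satisfying $\sup_\a\|F_\a'\|_\infty\le D$, by downward induction on $n\ge n_0$. Neither $n_0$ nor any implied constant will depend on $D$. Every admissible family is finite, so this proves the proposition.

Write $S=S_1+S_2$, where $S_1$ contains the terms with $|F_\a'(0)|<Q^B$ and $S_2$ contains the others. Since $\kappa<s\tau/160$ and $\eps$ is small, Lemma \ref{lem:moderate} gives
$$\int_{\Omega_{3n}}|S_1|\,d\mu\le\tfrac12Q^{-\kappa}.$$
If $Q^B>D$, then $S_2=0$ and we are done. This covers all large $n$ and starts the induction. We may therefore assume that the statement holds at generation $3n$.

Apply Lemma \ref{lem:domination} at generation $3n$ to $\phi=|S_2|^2$, and expand the square:
\begin{equation}\label{eq:expand}
\int_{\Omega_{3n}}|S_2|^2\,d\mu\le Q^{3\eps}\,Q^{-2s}\sum_{\a,\a'}\Big|\int_{\Omega_{9n}}Q^{-3s}\sum_{\b\in\cW_{3n}}e^{i(F_\a-F_{\a'})(T_\b y)}\,d\mu(y)\Big|.
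\end{equation}
Here $\a$ and $\a'$ run over the indices of $S_2$. Each integral is $\lesssim1$, so by \eqref{eq:pairs} the pairs which are not separated contribute $\lesssim Q^{-s/4}$.

Fix a separated pair, and let $H$ and $J$ be as in Lemma \ref{lem:difference}. By Lemma \ref{lem:counting}, the words $\b$ for which $I_\b$ meets $J$ contribute $\lesssim Q^{-s/4}$ to the integral. Let $\cA'\subset\cW_{3n}$ be the set of the remaining words. We claim that $(H\circ T_\b)_{\b\in\cA'}$ is $3n$-admissible.

Indeed, $\frac14Q^{-3-3\eps}\le|T_\b'|\le Q^{-3+3\eps}$. As $B=3A+4$, Lemma \ref{lem:difference} gives
$$|(H\circ T_\b)'|\ge\tfrac12Q^{-1/2}\cdot e^{-3}Q^B\cdot\tfrac14Q^{-3-3\eps}\ge Q^{3A}=Q_{3n}^A.$$
By the chain rule \eqref{eq:chain},
$$|\cN(H\circ T_\b)-\cN T_\b|\le12Q^{1/2}\cdot Q^{-3+3\eps}\le Q^{-3/2}=Q_{3n}^{-1/2}.$$
This proves the claim. Also $|(H\circ T_\b)'|\le2DQ^{-3+3\eps}\le D$. So the induction hypothesis applies, and the words in $\cA'$ contribute at most $Q_{3n}^{-\kappa}=Q^{-3\kappa}$ to the integral.

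We conclude that \eqref{eq:expand} is $\lesssim Q^{-s/4}+Q^{-3\kappa}\lesssim Q^{-3\kappa}$. By the Cauchy--Schwarz inequality, there is $C=C(s)$ such that
$$\int_{\Omega_{3n}}|S_2|\,d\mu\le Q^{C\eps-3\kappa/2}\le\tfrac12Q^{-\kappa},$$
provided that $C\eps\le\kappa/4$ and $n_0$ is large. Adding the two estimates closes the induction.
\end{proof}

\subsection{Completion of the proof of the main theorem}

Put $\eta=\kappa/(2A+4)$. It suffices to prove Theorem \ref{thm:main} for small $\eps$. By Lemma \ref{lem:typical} we can choose $m\ge n_0$ such that $G=\bigcap_{n\ge m}\Omega_n$ has measure greater than $1-\eps$.

Given a large $R$, let $n\ge m$ be the largest integer with $Q^{A+2}\le R$. Define
$$\nu=Q^{-s}\sum_{\a\in\cW_n}(T_\a)_*\big(\mu|_{\Omega_{3n}}\big).$$
Lemma \ref{lem:domination} says that $\mu|_G\le Q^\eps\nu$. So the total mass of $\nu$ is at least $\frac12Q^{-\eps}$, and it is at most $Q^{-s}\#\cW_n\le Q^\eps$. Let $\nu_R$ be the normalisation of $\nu$. Then $\mu|_G\le Q^{2\eps}\nu_R\le R^\eps\nu_R$.

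If $|\xi|\ge R$, the functions $F_\a=-2\pi\xi T_\a$, $\a\in\cW_n$, form an $n$-admissible family. Indeed $\cN F_\a=\cN T_\a$ and $|F_\a'|\ge|\xi|Q^{-1-\eps}\ge Q^A$. Since $\widehat\nu(\xi)=\int_{\Omega_{3n}}S\,d\mu$, Proposition \ref{prop:key} gives
$$|\widehat{\nu_R}(\xi)|\le2Q^{\eps-\kappa}\le R^{-\eta}$$
for $\eps<\kappa/4$ and large $R$. This proves Theorem \ref{thm:main}.\qed

\section{Applications and examples}\label{sec:applications}

In this section $U\ll V$ means that $U\le CV$, where $C$ is independent of $N$. The set $G$ is the one given by Theorem \ref{thm:main}. As $\mu(G)>1-\eps$, it suffices to prove each almost sure statement on $G$ for all small $\eps$.

\begin{proof}[Proof of Theorem \ref{thm:weyl}]
Let $N=2^j$. For an interval of indices $K\subset[1,N]$, put
$$\Delta_K(x)=\sup_J\big|\#\{k\in K:s_kx\bmod1\in J\}-|J|\,\#K\big|,\qquad P(K)=\#\{(k,l)\in K^2:|s_k-s_l|<R\}.$$
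For every integer $p\ge1$, the inequality \eqref{eq:transfer} gives
$$\int_G\Big|\sum_{k\in K}e^{2\pi ips_kx}\Big|^2\,d\mu(x)\le R^\eps\big(P(K)+(\#K)^2R^{-\eta}\big).$$
The Erd\H{o}s--Tur\'an inequality \cite[Chapter 1]{Montgomery} states that $\Delta_K(x)\ll1+\sum_{p\le N}p^{-1}|\sum_{k\in K}e^{2\pi ips_kx}|$. So by Minkowski's inequality,
$$\int_G\Delta_K^2\,d\mu\ll j^2R^\eps\big(P(K)+(\#K)^2R^{-\eta}\big).$$
Every interval $[1,M]$ with $M\le N$ is a disjoint union of at most $j+1$ dyadic intervals of indices, and $\Delta_K$ is subadditive in $K$. We apply the Cauchy--Schwarz inequality and sum over all dyadic intervals in $[1,N]$ to obtain
\begin{equation}\label{eq:maximal}
\int_G\max_{M\le N}\Delta_{[1,M]}^2\,d\mu\ll j^4R^\eps\big(P([1,N])+N^2R^{-\eta}\big).
\end{equation}

For a separated sequence, $P([1,N])\ll RN$. Take $R=N^{1/(1+\eta)}$. Since $\eta\le1/4$, the right-hand side of \eqref{eq:maximal} is $\ll N^{2-4\eta/5+2\eps}$. For small $\eps$, Chebyshev's inequality and the Borel--Cantelli lemma along $N=2^j$ give $\Delta_{[1,M]}(x)=O(M^{1-\eta/3})$ almost everywhere on $G$. This proves (1).

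For (2) take $R=N^{1/\eta}$. If $k<l$ and $s_l-s_k<R$, then $c(l-1)^{2/\eta}<R$, so $l\ll N^{1/2}$. Thus $P([1,N])\ll N$, and the right-hand side of \eqref{eq:maximal} is $\ll j^4N^{1+\eps/\eta}$. We conclude as before, choosing $\eps<\delta\eta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rajchman}]
If $\mu$ is not Rajchman, there is a separated sequence $(s_k)$ with $\widehat\mu(s_k)\to z\ne0$. By Theorem \ref{thm:weyl}, the averages $N^{-1}\sum_{k\le N}e^{-2\pi is_kx}$ tend to $0$ almost everywhere. Their integrals tend to $z$, which contradicts the dominated convergence theorem.

On a compact invariant subset of $X$ the digits are bounded, so every invariant measure on it has finite Lyapunov exponent. If the topological entropy is positive, the variational principle supplies an ergodic measure satisfying \eqref{eq:hyp}. We apply the first part and Theorem \ref{thm:weyl} to this measure.
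\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:littlewood}]
We may assume that $\delta<1$. Let $N$ be a large power of $2$, and put $\psi=(2N)^{-1+\delta}$ and $H=\lceil1/\psi\rceil$. Selberg's minorant \cite[Chapter 1]{Montgomery} is a real trigonometric polynomial $V$ of degree at most $H$ such that
$$V(t)\le\mathbf 1_{\{\|t-\gamma\|\le\psi\}},\qquad\widehat V(0)\ge\psi,\qquad|\widehat V(p)|\le3\psi\ \text{ for all }p.$$
Let $Z(x)=\sum_{N<k\le2N}\big(V(s_kx)-\widehat V(0)\big)$. If $\|s_kx-\gamma\|>\psi$ for all $k\in(N,2N]$, then $Z(x)\le-N\psi$.

The terms of $Z^2$ have frequencies $ps_k-p's_l$ with $0<|p|,|p'|\le H$, and coefficients $\ll\psi^2$. The moduli of these coefficients have sum $\ll N^2$. Take $R=N^{2/\eta}$, which is much smaller than $s_N$ by lacunarity. Given $k$ and $p$, the inequality $|ps_k-p's_l|<R$ forces $s_l/s_k\in[1/(2H),2H]$. This leaves $O(\log N)$ values of $l$, and for each of them at most one value of $p'$. Hence \eqref{eq:transfer} gives
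$$\int_GZ^2\,d\mu\ll R^\eps\big(NH\psi^2\log N+1\big)\ll N^{2\eps/\eta}N\psi\log N.$$
For small $\eps$ it follows that $\mu(G\cap\{Z\le-N\psi\})\ll N^{-\delta/2}$. This is summable over the powers of $2$. Since $\psi\le k^{-1+\delta}$ for $k\le2N$, the first claim follows from the Borel--Cantelli lemma.

For the second claim, let $s_k$ be the denominator of the $2k$th convergent of $\alpha$. This sequence is lacunary and $s_k\|s_k\alpha\|\le1$. Also $\log s_k\ll k$, because $\alpha$ is badly approximable. Now apply the first claim with $\delta/2$ in place of $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:examples}]
(1) Put $\bar\rho(r)=r\int_0^{1/r}\rho(t)\,dt$, which tends to $0$ with $r$. If $\widehat\mu(\xi)=O(\rho(|\xi|))$, then testing $\mu$ against a Fej\'er kernel gives $\mu(I)=O(\bar\rho(|I|))$ for all intervals $I$. Let $1^n$ be the word consisting of $n$ ones. Choose $2\le n_1<n_2<\cdots$ with $\bar\rho(|I_{1^{n_j}}|)\le4^{-j}$.

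Let the digits form a stationary renewal process in which successive $2$'s are separated by runs of $1$'s of independent lengths. A run has length $2n_j$ with probability $2^{-j}/n_j$, and length $0$ with the remaining probability. The mean distance between successive $2$'s is $3$. The resulting measure is ergodic and has positive entropy. It satisfies $\mu(I_{1^{n_j}})\ge2^{-j}/3$, so $\widehat\mu(\xi)\ne O(\rho(|\xi|))$.

(2) In the compact space of invariant probability measures on $B_2$, the measures on periodic orbits are dense, and the non-atomic ergodic measures are residual \cite{Sigmund}. A measure on a periodic orbit has $\limsup|\widehat\mu(\xi)|=1$, by Dirichlet's theorem. Hence the set $\{\mu:\sup_{\xi\ge n}|\widehat\mu(\xi)|>1/2\}$ is open and dense for every $n$. The claim follows from Baire's theorem.

(3) Let the digits be independent, and equal to $m_j$ with probability $2^{-j}$. We define the integers $1=m_1<m_2<\cdots$ inductively. Given $m_1,\dots,m_j$, choose $n$ so large that, with probability at least $9/10$, one of the first $n$ digits is at least $m_{j+1}$. On this event $x$ lies within $1/m_{j+1}$ of a finite set of rationals, which depends only on $n$ and $m_1,\dots,m_j$. Let $\xi_j\ge j$ be a common multiple of their denominators, and choose $m_{j+1}>\max(m_j,100\xi_j)$. Then $\operatorname{Re}\widehat\mu(\xi_j)\ge\frac9{10}\cos\frac{2\pi}{100}-\frac1{10}>\frac12$ for every $j$.
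\end{proof}

The Lyapunov exponent in (3) is necessarily infinite. A related failure of extremality for infinite Lyapunov exponent was found in \cite{FSU}. For other dynamically defined measures with slow Fourier decay, see \cite{BB}.

\section{Prospects}

\subsection{Fourier dimension}

The majorants in Theorem \ref{thm:main} depend on $R$, and we have not been able to remove the factor $R^\eps$. Is every ergodic measure satisfying \eqref{eq:hyp} absolutely continuous with respect to a single measure with polynomial Fourier decay? Does every compact invariant set of positive entropy have positive Fourier dimension? Our method controls events which are polynomially rare, and these questions require control of events of constant probability.

The exponent $\eta$ comes from the sum-product theorem and is small. In particular, we make no progress on the problem, recalled in \cite{JS}, of whether the badly approximable numbers form a Salem set.

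\subsection{Markov maps}

Lemma \ref{lem:domination} uses no special feature of the Gauss map. Continued fractions enter through bounded distortion and through the fact that different branches have well separated nonlinearities, which is the content of Lemma \ref{lem:nonlinear} and the second bound in Lemma \ref{lem:counting}. Some such hypothesis is necessary, since a singular invariant measure for $x\mapsto bx\bmod1$ violates Weyl's theorem along $s_k=b^k$. It would be interesting to know whether Theorem \ref{thm:main} holds for every real-analytic expanding circle map which is not affine.

\end{document}
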